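# Exact Rankwidth in Single-Exponential Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that, for a graph with $n$ vertices and $m$ edges and an integer $k$, in time $2^{O(k)}n+O(m)$ either constructs a rank decomposition of width at most $k$ or concludes that the rankwidth is more than $k$. Previously, no linear-time algorithm was known even for approximating rankwidth, and no exact algorithm had single-exponential dependence on $k$. The proof has two ingredients. The first is a $2^{O(k)}|V|^{O(1)}$ time exact algorithm for the branchwidth of an arbitrary connectivity function on a set $V$. The second is a linear-time reduction of rankwidth to instances of size $2^{O(k)}$. We also obtain an exact $2^{O(k)}n$ time algorithm for the branchwidth of a graph.

## 1 Introduction

A *connectivity function* on a finite set $V$ is a symmetric submodular function $f:2^V\to\mathbb Z_{\ge0}$ with $f(\emptyset)=0$. A *branch decomposition* of $f$ is a cubic tree whose leaves are the elements of $V$. Each edge divides $V$ into two *sides*, and the *width* of the decomposition is the largest value of $f$ on a side. The *branchwidth* $\mathrm{bw}(f)$ is the minimum width, or $0$ if $|V|\le1$.

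Fomin and Korhonen [FK24] gave a framework for 2-approximating branchwidth. Their main theorem is a 2-approximation of rankwidth in time $2^{2^{O(k)}}n^2$. We improve the ratio, the dependence on $k$, and the dependence on $n$ simultaneously. All our algorithms are deterministic and run on a word RAM, with graphs given by adjacency lists.

**Rankwidth.** Let $A$ be the adjacency matrix of a graph $G$ over $\mathrm{GF}(2)$. The *cut-rank* $\rho(X)=\operatorname{rank}A[X,V(G)\setminus X]$ is a connectivity function. Its branch decompositions are *rank decompositions*, and its branchwidth is the *rankwidth* of $G$ [OS06].

**Theorem 1.** *There is an algorithm that, given an integer $k$ and a graph $G$ with $n$ vertices and $m$ edges, in time $2^{O(k)}n+O(m)$ either computes a rank decomposition of width at most $k$, or correctly concludes that the rankwidth of $G$ is more than $k$.*

The constant in $O(m)$ does not depend on $k$.

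**Cliquewidth.** Rankwidth is at most cliquewidth, and a rank decomposition of width $k$ yields a $(2^{k+1}-1)$-expression [OS06]. Our algorithm can output this expression.

**Corollary 2.** *In time $2^{O(k)}n+O(m)$ one can compute a $(2^{2k+1}-1)$-expression of $G$, and in fact a $(2^{k+1}-1)$-expression, or conclude that the cliquewidth of $G$ is more than $k$.*

Consequently, the theorem of Courcelle, Makowsky, and Rotics [CMR00] on $\mathsf{MSO}_1$ problems gives linear-time algorithms even when no expression is supplied with the input.

**Connectivity functions.** The dependence on $k$ in Theorem 1 comes from a general result.

**Theorem 3.** *Let $f$ be a connectivity function on $V$ that can be evaluated in time $\gamma$. In time $2^{O(k)}\gamma|V|^{O(1)}$ one can either compute a branch decomposition of $f$ of width at most $k$, or correctly conclude that $\mathrm{bw}(f)>k$.*

In this oracle model, $2^{O(k)}$ is optimal up to the constant in the exponent. Indeed, for $k\ge1$ and $|V|=3k+1$, the function $\min\{|X|,|V\setminus X|,k+1\}$ has branchwidth $k+1$. Lower its value to $k$ on one set $S$ of size $k+1$ and on its complement. This gives the connectivity function of the rank-$(k+1)$ matroid whose only dependent $(k+1)$-set is $S$, and its branchwidth is at most $k$. Excluding all choices of $S$ takes $2^{\Omega(k)}$ queries.

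**Branchwidth of a graph.** The *border* of $X\subseteq E(G)$ is the set of vertices incident with both $X$ and $E(G)\setminus X$. The branchwidth of $G$ is the branchwidth of the function giving the size of the border.

**Theorem 4.** *There is an algorithm that, given an integer $k$ and an $n$-vertex graph $G$, in time $2^{O(k)}n$ either computes a branch decomposition of $G$ of width at most $k$, or correctly concludes that the branchwidth of $G$ is more than $k$.*

This improves both the 2-approximation of [FK24], which has the same running time, and the exact $2^{O(k^3)}n$ time algorithm of Bodlaender and Thilikos [BT97].

### 1.1 Previous work

The table lists the closest results on rankwidth. In it, $g(k)$ is at least doubly exponential.

| Reference | Width | Time | Remarks |
|---|---|---|---|
| Oum [O08] | $3k+1$ | $O(8^kn^4)$ | |
| Hliněný and Oum [HO08] | exact | $g(k)n^3$ | |
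| Fomin and Korhonen [FK24] | $2k$ | $2^{2^{O(k)}}n^2$ | |
| Korhonen and Sokołowski [KS24] | exact | $g(k)n2^{\sqrt{\log n}\log\log n}+O(m)$ | |
| Korhonen and Oum [KO26] | exact | $2^{O(k^2)}n^{O(1)}$ | all connectivity functions |
| This paper | exact | $2^{O(k)}n+O(m)$ | |

Korhonen and Oum [KO26] proved that the branchwidth of connectivity functions is fixed-parameter tractable. They split the instance along cuts whose two sides are *titanic* until $2^{O(k)}$ elements remain, and then apply the $|V|^{O(k)}$ time algorithm of Oum and Seymour [OS07]. We use their splitting step and their branching algorithm for covering by three sets. Theorem 3 removes the need for the $|V|^{O(k)}$ step.

Several other ideas have earlier sources.

- Grohe and Schweitzer computed tangles order by order in time $|V|^{O(k)}$ [GS16], and described tangles by sets of bounded size [GS15]. Recovering a decomposition by merging pairs of elements appears in [OS07].
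- Hierarchies of well-linked sets are central in Korhonen's work [K25a, K25b]. Shrinking the input geometrically and then undoing the contractions goes back to Bodlaender [B96].
- Near-twins were used for rankwidth in [KS24]. Dreier and Kuske [DK26] use them to compute Welzl orders in randomized near-linear time.
- Lemma 7.5 adapts the contract-and-split procedure of Levi and Ron [LR15]. Its treatment of high-degree vertices is related to [B96, KLS26].

**Organization of the paper.** Section 2 outlines the proofs and Section 3 fixes notation. Section 4 contains the combinatorial results and Section 5 proves Theorem 3. Section 6 gives the linear-time framework, which is applied to rankwidth in Section 7 and to graph branchwidth in Section 8.

## 2 Overview of the framework

### 2.1 Connectivity functions

We search for a tangle of order $k+1$, the obstruction to branchwidth at most $k$. A tangle of order $j$ can be described by $4^j$ sets. From such a description we either extend the tangle to order $j+1$, or compute a few sets one of which must contain any tangle of higher order.

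We split those sets greedily. If the splitting gets stuck at a set $M$, then $M$ defines a tangle $\mathcal T_M$ by an explicit formula, and we continue from it. There are only $|V|$ tangles of each order, so the search is short. The main combinatorial lemma shows that it cannot cycle while missing a tangle of order $k+1$.

### 2.2 Rankwidth

We build a hierarchy of titanic sets by repeated contraction. Undoing the contractions, while splitting along titanic cuts, leaves $O(n)$ instances of size $2^{O(k)}$ for Theorem 3.

To find sets to contract, we set aside a few vertices and write the remaining rows of the adjacency matrix as a sum of two matrices. One has few distinct rows. The other is sparse and has bounded treewidth. Partitioning the sparse matrix gives small vertex sets of small total cut-rank. Each round shrinks the graph by a factor $2^{\Omega(k)}$ and avoids reading the adjacency lists of the highest-degree vertices. This keeps the total cost of reading edges at $O(m)$.

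## 3 Notation

We write $\overline X=V\setminus X$ and $X+x=X\cup\{x\}$, and call $f(X)$ the *order* of $X$. Symmetry and submodularity give *posimodularity*:
$$f(X\setminus Y)+f(Y\setminus X)\le f(X)+f(Y).$$
Hence two or three sets can be shrunk to disjoint sets with the same union without increasing any order. We call this *uncrossing*.

For a partition $\mathcal P$ of $V$, the connectivity function $f/\mathcal P$ has the parts as its elements. We identify a set of parts with its union.

An algorithm is *fast* if it runs in time $2^{O(k)}\gamma|V|^{O(1)}$. For $D\subseteq U$, submodular minimization [IFF01] finds $\min\{f(Z):D\subseteq Z\subseteq U\}$ and the unique maximal minimizer in polynomial time.

A *tangle of order $j$* is a family $\mathcal T$ of sets of order less than $j$ such that

- (T1) if $f(X)<j$, then $X\in\mathcal T$ or $\overline X\in\mathcal T$;
- (T2) no three members, not necessarily distinct, cover $V$;
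- (T3) $V\setminus\{v\}\notin\mathcal T$ for every $v\in V$.

A set is *big* if its complement is a member. Big sets pairwise intersect and are not singletons. A set of order less than $j$ that is covered by two members is a member. An *extension* of $\mathcal T$ is a tangle of order $j+1$ containing $\mathcal T$.

A set $W$ is *titanic* if, whenever $W$ is partitioned into three possibly empty sets, one of them has order at least $f(W)$. Singletons and sets of order $0$ are titanic. A partition is titanic if all its parts are.

We use three known results.

**Proposition 3.1** ([RS91]; see [G16, Theorem 6.1]). *Let $\mathcal A\subseteq2^V$ be closed under subsets and contain all singletons. There is a partition $\mathcal Q\subseteq\mathcal A$ of $V$ with $\mathrm{bw}(f/\mathcal Q)\le j$ if and only if every tangle of order $j+1$ has a big set in $\mathcal A$.*

In particular, $\mathrm{bw}(f)\le k$ if and only if there is no tangle of order $k+1$. Also, if $\mathrm{bw}(f/\mathcal Q)\le j$, then in every tangle of order more than $j$ some part of $\mathcal Q$ is big.

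**Proposition 3.2** ([RS91, GS16]). *There are at most $|V|$ tangles of each order.*

**Proposition 3.3** ([HO08]; see also [KO26]). *If $\mathrm{bw}(f)\le h$ and $\mathcal P$ is a titanic partition whose parts have order at most $h$, then $\mathrm{bw}(f/\mathcal P)\le h$.*

## 4 Combinatorial results

### 4.1 Ranks and frames

Fix a tangle $\mathcal T$ of order $j\ge1$. A set is *thin* if it is contained in a member, and *full* otherwise. The *rank* of a set $D$ is
$$r(D)=\min\bigl(\{j\}\cup\{f(X):D\subseteq X\in\mathcal T\}\bigr).$$
A member $M$ is *tight* if $r(M)=f(M)$.

**Lemma 4.1.**
1. *A thin set $D$ lies in a unique maximal member of order $r(D)$, denoted by $\mathrm{cl}(D)$. This set is tight and equals $\{x:r(D+x)=r(D)\}$.*
2. *If $M$ is tight and $X\in\mathcal T$, then $f(X\cap M)\le f(X)$.*

*Proof.* If members $X,X'\supseteq D$ have order $r(D)$, then $f(X\cap X')\ge r(D)$. So $X\cup X'$ has order at most $r(D)$ and is a member. This gives (1). If (2) failed, then $X\cup M$ would have order less than $f(M)$ and be a member, contradicting tightness. ∎

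A family $\mathcal F$ is *complete* if for every $X\subseteq V$, either $X$ or $\overline X$ contains a set of $\mathcal F$. Put
$$\langle\mathcal F\rangle_j=\{X:f(X)<j\text{ and }X\text{ is disjoint from some set of }\mathcal F\}.$$
If $\mathcal F$ is complete, this family satisfies (T1).

A *frame* of $\mathcal T$ is a complete family of full sets. For a frame we have $\mathcal T=\langle\mathcal F\rangle_j$. Indeed, a member contains no full set, so its complement contains a set of $\mathcal F$. Conversely, if $X\in\langle\mathcal F\rangle_j$, then $\overline X$ contains a full set and is not a member.

Thus a frame lets us compute ranks and closures with polynomially many submodular minimizations per set of $\mathcal F$.

### 4.2 Tangles defined by unsplittable sets

A set $M$ with $|M|\ge2$ is *unsplittable* if it has no partition into two nonempty sets of order at most $f(M)$. By uncrossing, it is then not the union of two proper subsets of order at most $f(M)$. Define
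$$\mathcal T_M=\{X:\ f(X)\le f(M),\ \ f(X\cap M)\le f(M),\ \ M\not\subseteq X\}.$$

**Lemma 4.2.** *Let $M$ be unsplittable and tight in a tangle $\mathcal S$. Then $\mathcal T_M$ is a tangle of order $f(M)+1$. It contains $\overline M$ and all members of $\mathcal S$ of order less than $f(M)$. The rank in $\mathcal T_M$ of a set $D\subseteq M$ is*
$$r_M(D)=\min\bigl(\{f(M)+1\}\cup\{f(Z):D\subseteq Z\subsetneq M\}\bigr).$$

*Proof.* Let $j=f(M)$. Let $X\in\mathcal S$ have order at most $j$. By Lemma 4.1, $f(X\cap M)\le j$. Hence $X\in\mathcal T_M$ unless $M\subseteq X$. In that case $\overline X\in\mathcal T_M$, and $f(X)=j$ by tightness. This proves (T1) and the claim about members of $\mathcal S$.

Next, every $X\in\mathcal T_M$ that meets $M$ belongs to $\mathcal S$. Otherwise $\overline X\in\mathcal S$, so $f(M\setminus X)\le j$, and $(M\cap X,M\setminus X)$ would split $M$.

Suppose three members of $\mathcal T_M$ cover $V$. Two members cannot cover $M$, so all three meet $M$. Then all three lie in $\mathcal S$, a contradiction. This proves (T2).

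If $V\setminus\{v\}\in\mathcal T_M$, then $v\in M$ and $(\{v\},M\setminus\{v\})$ splits $M$. This proves (T3).

Finally, every proper subset of $M$ of order at most $j$ is in $\mathcal T_M$. Conversely, if $X\in\mathcal T_M$, then $X\cap M$ is a proper subset of $M$ of order at most $f(X)$, because it is empty or $X\in\mathcal S$. The formula for the rank follows. ∎

**Lemma 4.3.** *Let $\mathcal T^*$ be a tangle. There is no infinite sequence $\mathcal S_0,M_1,\mathcal S_1,M_2,\dots$ of tangles $\mathcal S_i$ and unsplittable sets $M_i$ such that, for all $i\ge1$, the set $M_i$ is tight in $\mathcal S_{i-1}$ and big in $\mathcal T^*$, and $\mathcal T_{M_i}\subseteq\mathcal S_i$.*

*Proof.* Let $j$ be the least value that $f(M_i)$ takes infinitely often. Discard an initial segment so that $f(M_i)\ge j$ for all $i$. Let $a<b$ be consecutive indices at which the value $j$ occurs. It suffices to prove $M_b\subsetneq M_a$, since this gives an infinite strictly decreasing sequence of sets.

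For $a<i<b$ we have $f(M_i)>j$. By Lemma 4.2, members of order at most $j$ pass from $\mathcal S_{i-1}$ to $\mathcal S_i$. Hence $\mathcal T_{M_a}\subseteq\mathcal S_{b-1}$. As $M_b\in\mathcal S_{b-1}$ has order $j$, it follows that $M_b\in\mathcal T_{M_a}$. That is, $M_a\cap M_b$ is a proper subset of $M_a$ of order at most $j$. It is nonempty, because both sets are big in $\mathcal T^*$.

Since $M_a$ is unsplittable, $f(M_a\setminus M_b)>j$. By posimodularity, $f(M_b\setminus M_a)<j$. Since $M_b$ is unsplittable, $M_b\setminus M_a$ is empty. ∎

### 4.3 Titanic sets

The next two facts are variants of known properties of titanic and well-linked sets [HO08, K25a, KO26].

**Lemma 4.4.** *Let $\mathrm{bw}(f)\le k$, $|V|\ge2$, and let $W$ be titanic. Then $f(W)\le2k$. If $\overline W$ is also titanic, then $f(W)\le k$.*

*Proof.* Suppose $f(W)>k$, and take a decomposition of width at most $k$. On each edge, draw an arrow towards a side $X$ whenever $f(W\cap X)\ge f(W)$. No arrow points to a leaf. Since $W$ is titanic, every node has an outgoing arrow. So some edge, with sides $X$ and $\overline X$, has two arrows.

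By submodularity, $f(\overline W\setminus X)=f(W\cup X)\le f(X)\le k$, and likewise $f(\overline W\cap X)\le k$. Therefore $f(W)\le2k$ and $\overline W$ is not titanic. ∎

**Lemma 4.5.** *Let $W$ be a union of parts of $\mathcal P$, all of them titanic. If $W$ is titanic in $f/\mathcal P$, then it is titanic in $f$.*

*Proof.* Let $(W_1,W_2,W_3)$ partition $W$, and let $P\subseteq W$ be a part of order $p$. If $f(P\setminus W_i)<p$, then $f(P\cap W_i)\ge p$, because $P$ is titanic. This happens for at most one $i$, since for $i\ne l$ posimodularity gives
$$f(P\cap W_i)+f(P\cap W_l)\le f(P\setminus W_i)+f(P\setminus W_l).$$
So we can choose $i$ with $f(P\cap W_i)\ge p$ and $f(P\setminus W_l)\ge p$ for both $l\ne i$. By submodularity and posimodularity, moving all of $P$ into $W_i$ increases none of the three orders. Doing this for each part in turn gives a partition of $W$ that splits no part. One of its sets has order at least $f(W)$. ∎

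## 5 Computing the branchwidth of a connectivity function

All orders and thresholds in this section are $O(k)$.

### 5.1 Subroutines

The first subroutine is the branching algorithm of [KO26], with restrictions on the three sets.

**Lemma 5.1.** *Given $U_1,U_2,U_3\subseteq U$ and $h\ge0$, a fast algorithm finds a partition of $U$ into possibly empty sets $Z_i\subseteq U_i$ of order at most $h$, if one exists.*

*Proof.* Maintain sets $D_i\subseteq U_i$, initially empty. Let $Z_i$ be the maximal set of minimum order between $D_i$ and $U_i$. If some $f(Z_i)>h$, abandon the branch. If the sets $Z_i$ cover $U$, uncross them and return. Otherwise choose an uncovered $x\in U$, and for each $i$ with $x\in U_i$ branch on adding $x$ to $D_i$.

This strictly increases $f(Z_i)$, so the depth is at most $3h+1$. A branch consistent with a solution is never abandoned. ∎

Lemma 5.1 gives fast algorithms for the following tasks.

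- Split a set $X$ or certify that it is unsplittable. Try $U_1=X\setminus\{a\}$, $U_2=X\setminus\{b\}$, $U_3=\emptyset$ for all $a,b\in X$.
- Test whether a set is titanic, and find a violating partition if it is not. By recursion, a set of order $h$ can be partitioned into at most $3^h$ titanic sets.
- For a complete family $\mathcal F$ of size $2^{O(k)}|V|^{O(1)}$, test whether $\langle\mathcal F\rangle_j$ is a tangle, and otherwise find members violating (T2) or (T3). For (T2), let the $U_i$ be the complements of three sets of $\mathcal F$.

**Lemma 5.2.** *Let $\mathcal T$ be a tangle of order $j$ and let $\overline M\in\mathcal T$. Given an oracle for the ranks of subsets of $M$, a fast algorithm computes a frame of $\mathcal T$ with at most $4^j$ sets.*

*Proof.* Branch on pairs $(D_1,D_2)$, starting from two empty sets. If one of them has rank $j$, output it and end the branch. Otherwise choose $x\in M$ whose addition increases the rank of each of them. Such an $x$ exists because $\overline M$, $\mathrm{cl}(D_1)$, and $\mathrm{cl}(D_2)$ do not cover $V$. Branch on adding $x$ to $D_1$ or to $D_2$.

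The depth is less than $2j$. For any $X$, the branch that keeps $D_1\subseteq X$ and $D_2\subseteq\overline X$ shows that the output is complete. ∎

Taking $M=V$, we may store every tangle by a frame of at most $4^j$ sets.

For an unsplittable $M$, let $\mathcal F_M$ be the result of running this procedure with the function $r_M$ and $j=f(M)+1$. If the procedure finishes, $\mathcal F_M$ is complete. If $M$ is tight in some tangle, then by Lemma 4.2 it does finish, and $\mathcal F_M$ is a frame of $\mathcal T_M$.

**Lemma 5.3.** *Given a set $X$, a fast algorithm computes a family $\mathrm{Sp}(X)$ of disjoint unsplittable subsets of $X$, each of order at most $f(X)$, such that for every tangle:*
1. *if $X$ is big, then some set of $\mathrm{Sp}(X)$ is big;*
2. *if $X$ is tight, then all sets of $\mathrm{Sp}(X)$ are tight.*

*Proof.* Return the empty family if $|X|\le1$, and $\{X\}$ if $X$ is unsplittable. Otherwise split $X$ into nonempty sets $X_1,X_2$ of order at most $f(X)$.

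While there are $i$ and $Z$ with $X_i\subseteq Z\subseteq X$ and $f(Z)<f(X_i)$, replace $X_i$ by $Z$ and uncross. Both sets remain proper subsets of $X$, and the sum of their orders decreases. When this stops, return $\mathrm{Sp}(X_1)\cup\mathrm{Sp}(X_2)$. There are at most $2|X|+1$ calls.

If $X$ is big, then so is $X_1$ or $X_2$, which gives (1). Suppose $X$ is tight. Then $X_i$ is a member, and every member $S\supseteq X_i$ satisfies $f(S)\ge f(S\cap X)\ge f(X_i)$ by Lemma 4.1. So $X_i$ is tight, which gives (2). ∎

### 5.2 Extending a tangle

**Lemma 5.4.** *Given a tangle $\mathcal T$ of order $j\ge1$, a fast algorithm finds an extension of $\mathcal T$ or concludes that none exists.*

*Proof.* Call a complete family $\mathcal F$ *successful* if its sets are full in $\mathcal T$ and $\langle\mathcal F\rangle_{j+1}$ is a tangle. This can be tested fast. The tangle is then an extension: a member of $\mathcal T$ contains no set of $\mathcal F$, so its complement contains one.

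Let $\mathcal D$ be the stored frame of $\mathcal T$. For each $D\in\mathcal D$ maintain a set $K_D$, which is initially empty and contains $D$ once it is nonempty. Repeat the following steps.

1. Form a family $\mathcal F$. If $K_D=\emptyset$, include $D$. Otherwise include $\overline{K_D}$ and all sets $D+x$ with $x\notin K_D$. The family is complete, since a set containing $D$ either contains some $D+x$ or is disjoint from $\overline{K_D}$.
2. If $\mathcal F$ is successful, return its tangle. If some set of $\mathcal F$ is thin in $\mathcal T$, report that no extension exists. Otherwise find at most three members of $\langle\mathcal F\rangle_{j+1}$ violating (T2) or (T3). Call their complements *candidates*. Each candidate has order at most $j$ and contains a set of $\mathcal F$.
3. For each candidate $X$ and each $M\in\mathrm{Sp}(X)$ of order $j$, try to compute $\mathcal F_M$. If it is successful, return its tangle.
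4. Choose a candidate $X$ with $\mathrm{Sp}(X)\subseteq\mathcal T$, and $D\in\mathcal D$ with $D\subseteq X\not\subseteq K_D$. Replace $K_D$ by $K_D\cup X$. If there is no such choice, report that no extension exists.

There are at most $4^j|V|+1$ iterations, and any returned tangle is an extension. Suppose that an extension $\mathcal T'$ exists. We show that $K_D\in\mathcal T'$ always holds and that no negative report is made.

By this invariant, $\overline{K_D}$ is big in $\mathcal T'$, so all sets of $\mathcal F$ are full in $\mathcal T$. The violating sets from step 2 cannot all lie in $\mathcal T'$. Hence some candidate $X$ does.

This $X$ is full in $\mathcal T$, so it has order $j$ and is tight in $\mathcal T'$. By Lemma 5.3, every $M\in\mathrm{Sp}(X)$ is tight in $\mathcal T'$. If one of them has order $j$, then $\mathcal T_M$ is an extension of $\mathcal T$ by Lemma 4.2, and step 3 returns. Otherwise $\mathrm{Sp}(X)\subseteq\mathcal T$.

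Conversely, any candidate $X$ with $\mathrm{Sp}(X)\subseteq\mathcal T$ lies in $\mathcal T'$ by Lemma 5.3(1). It therefore contains no set $\overline{K_D}$. As it contains a set of $\mathcal F$, a suitable $D$ exists in step 4.

It remains to check the invariant when $K_D\neq\emptyset$. The set $K_D\cap X$ contains $D$ and lies inside a member of $\mathcal T'$. If its order were less than $j$, it would be in $\mathcal T$, although $D$ is full. So its order is at least $j$. Hence $f(K_D\cup X)\le j$ and $K_D\cup X\in\mathcal T'$. ∎

### 5.3 Tangles with no extension

**Lemma 5.5.** *Given a tangle $\mathcal T$ of order $j\ge1$ with no extension, a fast algorithm computes at most $|V|$ unsplittable sets that are tight in $\mathcal T$, such that in every tangle of order more than $j$ one of them is big.*

*Proof.* Let $\mathcal P$ be a partition into singletons and thin sets. The members of $\mathcal T$ that are unions of parts form a tangle $\mathcal T/\mathcal P$ of $f/\mathcal P$. A frame for it is obtained by replacing each set of our frame by the parts that meet it.

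Start with the partition into singletons. As long as possible, merge two parts whose union is thin, subject to $\mathcal T/\mathcal P$ still having no extension. Lemma 5.4 tests this condition. We claim that the final partition satisfies $\mathrm{bw}(f/\mathcal P)\le j$.

Apply Proposition 3.1 to $f/\mathcal P$, with $\mathcal A$ consisting of the single parts and the thin sets of $\mathcal T/\mathcal P$. We get a partition $\mathcal Q\subseteq\mathcal A$ with $\mathrm{bw}(f/\mathcal Q)\le j$. Choose it with as few thin parts of order $j$ as possible.

Suppose $Q$ is such a part. Let $S\supseteq Q$ be a member of $\mathcal T/\mathcal P$ of minimum order. For every union of parts $X$ disjoint from $Q$ we have $f(S\setminus X)\ge f(S)$, and so $f(X\setminus S)\le f(X)$. Thus moving all of $S$ into the leaf $Q$, and deleting emptied leaves, increases the order of no side of the decomposition. This removes a thin part of order $j$ and creates none, a contradiction. So each part of $\mathcal Q$ is a member of $\mathcal T$ or a part of $\mathcal P$.

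If some part of $\mathcal Q$ contained two parts of $\mathcal P$, we could have merged them. Indeed, an extension after that merge would have a big part of $\mathcal Q$, whereas every part of $\mathcal Q$ is a member or a single element. Hence $\mathcal Q=\mathcal P$, proving the claim.

The non-singleton parts of $\mathcal P$ are thin. Output the union of the families $\mathrm{Sp}(\mathrm{cl}(P))$ over these parts $P$, each family having at most $|V|$ sets. In a tangle of order more than $j$, some such $P$ is big, hence so is $\mathrm{cl}(P)$. Lemma 5.3 then gives the required properties. The output has at most $|V|^2$ sets, and we reduce it to at most $|V|$ as follows.

Two output sets $M,M'$ are tight in $\mathcal T$, so $f(M\cap M')\le\min\{f(M),f(M')\}$ by Lemma 4.1. If they intersected without being nested, posimodularity would split one of them. So the inclusion-maximal output sets are disjoint, and we keep only these. All output sets have order less than $j$, so a maximal set containing a big one is big. ∎

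### 5.4 General algorithm

*Proof of Theorem 3.* Assume $|V|\ge2$. Add $1$ to $k$ and to the order of every set other than $\emptyset$ and $V$. This gives an equivalent instance in which $\{\emptyset\}$ is a tangle of order $1$.

Maintain a list of distinct tangles, starting with $\{\emptyset\}$, and process each of them once:

- If it has order $k+1$, conclude that $\mathrm{bw}(f)>k$.
- Otherwise, if Lemma 5.4 finds an extension, add the extension.
- Otherwise, add $\mathcal T_M$ for each set $M$ given by Lemma 5.5.

Duplicates can be recognized fast. Two tangles of order $j$ differ exactly when some set of order less than $j$ contains a set of the first frame and avoids a set of the second. By Proposition 3.2, the list has at most $(k+1)|V|$ entries, so the algorithm is fast.

Suppose it finishes without reaching order $k+1$, although a tangle $\mathcal T^*$ of that order exists. Every listed tangle is then contained in a listed tangle with no extension. Let $\mathcal S_0$ be one with no extension. Given $\mathcal S_{i-1}$, let $M_i$ be one of its sets from Lemma 5.5 that is big in $\mathcal T^*$. Let $\mathcal S_i\supseteq\mathcal T_{M_i}$ be a listed tangle with no extension. This sequence contradicts Lemma 4.3. So the algorithm decides whether $\mathrm{bw}(f)\le k$.

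To construct a decomposition, repeatedly find two elements whose merging keeps the branchwidth at most $k$, until at most three elements remain. Two leaves with a common neighbor in an optimal decomposition form such a pair. The merges define a decomposition of width at most $k$. ∎

## 6 Decomposing along a titanic hierarchy

A *titanic hierarchy* is a rooted tree with leaf set $V$ in which every internal node has at least two children and the leaves below each node form a titanic set. We identify a node with this set.

To work in linear time, we represent functions $f/\mathcal Q$ having $2^{O(k)}$ parts, each of order $O(k)$, by *models*. A hierarchy is *supported* if a model for $\mathcal Q=\{V\}$ is available and the following operations take $2^{O(k)}$ time:

- *evaluate* $f/\mathcal Q$;
- *merge* a set of parts whose union has order $O(k)$, obtaining a new model;
- *expand* a part, that is, replace it by its children in the hierarchy. This is applied only to $V$ and to parts created by earlier expansions.

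**Lemma 6.1.** *Given a supported titanic hierarchy in which every node has $2^{O(k)}$ children, in time $2^{O(k)}|V|$ one can compute a branch decomposition of width at most $k$ or conclude that $\mathrm{bw}(f)>k$.*

*Proof.* Assume $|V|\ge3$ and $\mathrm{bw}(f)\le k$. If a bound below fails, we report that $\mathrm{bw}(f)>k$.

We maintain a tree whose leaves are nodes of the hierarchy and partition $V$. For each edge between internal nodes, both sides are titanic. The *torso* of an internal node $t$ is $f/\mathcal Q_t$, where $\mathcal Q_t$ consists of the sides pointing away from $t$. We store a model of each torso. The partition $\mathcal Q_t$ is titanic, so the torso has branchwidth at most $2k$ by Lemma 4.4 and Proposition 3.3.

Start with a star whose leaves are the children of $V$. Repeatedly expand a non-singleton leaf, attaching its children to its neighbor. At the start and after each expansion, split nodes as follows until all degrees are less than $3^{2k+2}$.

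Let $t$ have degree $d\ge3^{2k+2}$, and note that $d=2^{O(k)}$. By Theorem 3, compute a decomposition of its torso of width at most $2k$. Take an edge with at least $d/3$ elements on each side. Following [KO26], while one side is not titanic, partition it into three sets of smaller order and replace the cut by the largest of them and its complement. This happens at most $2k$ times, so both final sides have at least three elements. They are titanic in $f$ by Lemma 4.5. Split $t$ along this cut, using two merge operations to obtain the new models.

There are at most $|V|$ expansions and at most $|V|$ splits, each taking $2^{O(k)}$ time. At the end all leaves are singletons, and all sides have order at most $k$ by Lemma 4.4. By Proposition 3.3, every torso has branchwidth at most $k$. Apply Theorem 3 to each torso and glue the results. ∎

## 7 Computing rankwidth

We construct a supported titanic hierarchy for $\rho$. Assume $k\ge1$ and $n\ge4$. The analysis assumes that $G$ has rankwidth at most $k$. If a stated size or time bound fails, the algorithm reports that the rankwidth is larger. Models are exact regardless of this assumption, so any decomposition that is returned has width at most $k$.

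### 7.1 Models and rounds

A *basis* of a nonempty set $P\subseteq V(G)$ is a minimal nonempty subset $B_P$ whose rows span the rows of $A[P,\overline P]$. Thus $|B_P|\le\max\{1,\rho(P)\}$.

A model of a partition consists of a basis of each part and the subgraph induced by all these bases. Since $A$ is symmetric, restricting to bases preserves the cut-rank of every union $X$ of parts. It also preserves the linear dependencies among the retained rows of $A[X,\overline X]$. Hence evaluating and merging can be done by Gaussian elimination.

For each internal node $P$ of the hierarchy we store a *record*. It contains a basis $B_P$ chosen from the bases of the children, and the graph induced by the children's bases. For each vertex of that graph, it also expresses the vertex's row of $A[P,\overline P]$ in terms of $B_P$. Records make expansion possible in $2^{O(k)}$ time.

The hierarchy is built in rounds. Put $c=4^k$ and $y=2^{Ck}$, where $C$ is a sufficiently large constant. At the start of a round we have a titanic partition $\mathcal P$, initially into singletons. By Lemma 4.4, its bases have at most $2k$ vertices. Let $G'$ be the subgraph induced by the bases and let $\nu=|V(G')|$. During the round we work in $G'$ and identify each part with its basis.

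By Proposition 3.3, $\rho/\mathcal P$ has a decomposition $T^*$ of width at most $2k$. Replacing each leaf by a tree on its basis gives a rank decomposition $T$ of $G'$ of width at most $2k$. The trees $T^*$ and $T$ are used only in the analysis.

Let $\delta_1\ge\dots\ge\delta_n$ be the degrees in $G$, and put
$$\mu(\nu)=\sum_{\nu/(2y)<i\le\nu}\delta_i.$$

**Lemma 7.1.** *If $\nu>y$, then in time $O(\mu(\nu))+2^{O(k)}\nu$ one can compute a coarser titanic partition, with at least two parts, whose bases have at most $\nu/\sqrt y$ vertices in total. Each new part is a union of $2^{O(k)}$ old parts and comes with its record.*

The next three subsections prove this lemma. Constants multiplying $\mu(\nu)$ are independent of $k$.

### 7.2 Making the adjacency matrix sparse

A *region* of a cubic tree is an intersection of two, possibly equal, sides.

**Lemma 7.2.** *For every nonempty set $R$ of leaves of a cubic tree with $\nu$ leaves, the leaves can be partitioned into at most $3|R|$ regions, each a singleton of $R$ or disjoint from $R$. For every integer $b\ge2$, they can be partitioned into $O(1+\nu/b)$ regions of size less than $b$.*

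*Proof.* For $|R|=1$, take $R$ and its complement. Otherwise, the minimal subtree containing $R$ consists of $2|R|-3$ maximal paths without branching. The leaves hanging from the interior of one such path form a region. Add the singletons of $R$.

For the second statement, embed the tree in the plane and let $R$ contain every $\lfloor b/2\rfloor$-th leaf in cyclic order. A region consists of at most two cyclic intervals, so a region disjoint from $R$ has size less than $b$. ∎

A square matrix $F$ indexed by $V(G')$ is *$a$-narrow* if $F[X,\overline X]$ has at most $a$ distinct rows for each side $X$ of $T$. The adjacency matrix of $G'$ is $c$-narrow.

For $R\subseteq V(G')$, an *$R$-class* is a maximal set of vertices outside $R$ with the same neighborhood in $R$. Choose a *center* in each class. The *difference matrix* $D$ has row $D_u=N(u)\triangle N(z)$ if $u$ lies in a class with center $z$, and a zero row if $u\in R$. We identify rows with their supports, and write $\|D\|$ for the number of ones.

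**Lemma 7.3.** *Let $R\neq\emptyset$.*
1. *An $a$-narrow matrix has at most $3a^2|R|$ distinct rows when restricted to the columns $R$.*
2. *Each side of $T$ splits at most $c^2$ of the $R$-classes.*
3. *The difference matrix is $c'$-narrow, where $c'=2c^3$.*

*Proof.* For (1), apply Lemma 7.2. If a region $X\cap X'$ is disjoint from $R$, then a row in it is determined on $R$ by its restrictions to $\overline X$ and $\overline{X'}$.

For (2), let a class contain $u\in X$ and $v\in\overline X$. Its neighborhood in $R$ is determined by $N(u)\setminus X$ and $N(v)\cap X$.

For (3), a nonzero row of $D[X,\overline X]$ is the sum of two rows of $A[X,\overline X]$, or the sum of one such row and the restricted row of the center of a split class. So there are at most $1+c^2+c^3$ distinct rows. ∎

Call the $\lceil\nu/y\rceil$ vertices of $G'$ of largest degree in $G$ *heavy*. The other vertices have $G$-degrees summing to at most $\mu(\nu)$. Each has degree at most $d=\delta_{\lceil\nu/y\rceil}$, and $\nu d/y\le2\mu(\nu)$.

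**Lemma 7.4.** *In time $O(\nu+\mu(\nu))$ one can compute a set $R$ of size $O(\nu/y)$ containing the heavy vertices, the $R$-classes, and a difference matrix with at most $y^{40}$ ones in each row.*

*Proof.* Start with the heavy vertices as $R$. Compute the classes by partition refinement, and choose in each class a center of minimum degree. This reads only the adjacency lists of non-heavy vertices. It gives a matrix $D$ with $\|D\|=O(\mu(\nu))$ and at most $2d$ ones per row.

Suppose the rows have at most $x^{40}$ ones, for an integer $x>y$. We add at most $3\nu/x$ vertices to $R$ so that the new rows have at most $x^{39}$ ones.

*Step 1.* Add to $R$ all columns with more than $x^{41}$ ones, and ignore these columns in the remaining steps. There are at most $\nu/x$ of them.

*Step 2.* Put $b=x^{38}$ and scan the rows. Whenever a row has ones in at least $b$ unassigned columns, make all those columns a new *block*. Every block has size between $b$ and $x^{40}$. At the end, every row has fewer than $b$ ones outside the blocks.

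We claim that at most $x^4\nu$ pairs of a row and a block meet. We may assume that a block exists, so $\nu\ge b$.

First, a side $X$ splits at most $2c'$ blocks. Indeed, rows outside $X$ that create blocks meeting $X$ have distinct restrictions to $X$, because the first of two rows with equal restrictions takes all the available columns. The same holds with $X$ and $\overline X$ exchanged.

Now partition $V(G')$ into $O(\nu/b)$ regions of size less than $b$, and consider one region $W=X\cap X'$. Each block meeting $W$ is split by $X$ or $X'$, so there are at most $4c'$ such blocks. The rows outside $X$ have at most $c'$ restrictions to $X$. By Step 1, a restriction with a one in a non-ignored column is shared by at most $x^{41}$ rows. The same holds for $X'$. Hence at most $b+2c'x^{41}$ rows meet $W$. The number of pairs is therefore $O(c'^2x^3\nu)\le x^4\nu$, as claimed.

*Step 3.* Add to $R$ all vertices whose rows meet more than $x^5$ blocks. By the claim, there are at most $\nu/x$ of them.

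*Step 4.* Cut each block into *chunks* of size between $x^9$ and $2x^9$. For each chunk, find the distinct restrictions of rows to it by partition refinement. By Lemma 7.3 there are at most $x^{10}$.

Consider the pairs of restrictions that differ on at least an $x^{-7}$ fraction of the chunk. Among any set of such pairs, some column distinguishes at least an $x^{-7}$ fraction. So the greedy algorithm distinguishes all of them with at most $20x^7\ln x+1\le x^8$ columns, in time $O(x^{37})$. Add these columns to $R$. Over all chunks, this adds at most $\nu/x$ vertices.

Let $u,v$ lie in one new class. They were in one old class, so $N(u)\triangle N(v)=D_u\triangle D_v$, and this set avoids the new $R$. It has fewer than $2b$ elements outside the blocks. It meets at most $2x^5$ blocks, each in at most an $x^{-7}$ fraction. Hence its size is at most
$$2x^{38}+2x^5\cdot x^{-7}\cdot x^{40}\le x^{39}.$$

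The new classes are found by partition refinement on $D$. In each, choose as center a vertex $z$ with the shortest row, and compute the new rows as $D_u\triangle D_z$. The whole iteration takes time $O(\|D\|+\nu x^{28})$.

Begin with $x_0=\lceil(2d)^{1/40}\rceil$, and continue with $x_{i+1}=\lceil x_i^{39/40}\rceil\le x_i/2$ as long as $x_i>y$. The added sets have total size $O(\nu/y)$. If any iteration is performed, their total time is $O(\mu(\nu)+\nu x_0^{39})$, and $\nu x_0^{39}=O(\nu d/y)=O(\mu(\nu))$. ∎

### 7.3 Partitioning a graph of small treewidth

We need an algorithm whose dependence on treewidth is polynomial, since we will apply it with treewidth $2^{O(k)}$. Write $N_H(S)$ for the neighbors of $S$ outside $S$.

**Lemma 7.5.** *Let $H$ have $p$ nodes and treewidth at most $t$, where $t\ge1$. In time $(ty)^{O(1)}p$ one can find disjoint sets $S_1,\dots,S_q$, each of size $(ty)^{O(1)}$, that cover all but $O(p/y)$ nodes and satisfy $q+\sum_i|N_H(S_i)|=O(1+p/y)$.*

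*Proof.* Put $\Delta=t^3y$ and call nodes of degree more than $\Delta$ *hubs*. Their number $h$ is at most $2p/(t^2y)$. Hubs will be left uncovered.

We first partition the other nodes into connected *cells* of size at most $\sigma$, with at most $p/y$ edges between cells. Here $\sigma$ is a large constant times $t^3\Delta y$. Start with singletons, and let $w\le tp$ be the number of edges between cells.

The quotient by the cells is a minor of $H$, so it is $t$-degenerate. Its edges can therefore be partitioned into $2t$ star forests in time $O(tp)$. One of them represents at least $w/(2t)$ edges of $H$. Merge the cells in each of its stars.

A merged set $U$ has size at most $\sigma(1+\sigma\Delta)$. Compute a tree decomposition of $H[U]$ of width $O(t^2)$, which takes polynomial time [FLPSW18]. Deleting at most $|U|/\sigma$ bags leaves components of size at most $\sigma$. Take these components and the individual deleted nodes as the new cells.

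This cuts $O(t^2\Delta p/\sigma)\le p/(4ty)$ edges in total. So while $w>p/y$, an iteration multiplies $w$ by at most $1-1/(4t)$. Thus $O(t\log(ty))$ iterations suffice.

It remains to control neighbors that are hubs. The incidence graph between cells and hubs is a minor of $H$. If $s$ cells each have more than $2t$ neighboring hubs, their number $e$ of incidences satisfies $2ts\le e\le t(s+h)$, so $e\le2th$. Make each of these cells, and each cell with no neighboring hub, a set of its own.

For each remaining cell, make its neighboring hubs a clique. The resulting graph on the hubs has treewidth less than $2t(t+1)$. To see this, take a tree decomposition of the incidence graph, replace each remaining cell by its hubs, and delete the other cells. So we can order the hubs so that each has fewer than $2t(t+1)$ later neighbors.

Assign each remaining cell to its first neighboring hub. All cells assigned to one hub together have $O(t^2)$ neighboring hubs. Group them into sets of $t^2y$ cells, with at most one smaller set per hub. These sets have $O(t^2)\cdot(h+p/(t^2y))=O(p/y)$ neighboring hubs in total.

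Finally, merge sets of size less than $y$ until at most one is left. This does not increase $\sum_i|N_H(S_i)|$. ∎

### 7.4 One round

*Proof of Lemma 7.1.* Compute $R$ and $D$ by Lemma 7.4. By Lemma 7.3, there are $O(c^2\nu/y)$ classes.

Define a graph $H$ whose nodes are the parts and the classes. A part $P$ is adjacent to the classes that meet it, and to each other part that meets $D_u$ for some $u\in P$.

We bound the treewidth of $H$. Assign to a class the minimal subtree of $T^*$ containing the parts that meet it. Assign to a part $P$ the minimal subtree containing $P$ and all parts with a vertex $u$ such that $D_u\cap P\neq\emptyset$. Adjacent nodes of $H$ receive intersecting subtrees.

By Lemma 7.3, an edge of $T^*$ with side $X$ lies in the subtrees of at most $c^2$ classes. It lies in the subtrees of at most $2c'y^{40}$ parts, because $D[X,\overline X]$ and $D[\overline X,X]$ each have at most $c'y^{40}$ nonzero columns. At most $2k+1$ subtrees consist of any one given leaf. Hence $H$ has treewidth at most $y^{41}$.

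Apply Lemma 7.5 to $H$. Let $U_i$ be the union of the parts in $S_i$ that avoid $R$. Let $a_i$ count the classes in $S_i$, and let $b_i$ count the parts in $S_i$ that meet $R$.

Every adjacency row of a vertex $u\in U_i$ is the row of its center plus $D_u$. The class of $u$ lies in $S_i\cup N_H(S_i)$, and so does every part meeting $D_u$. Consequently
$$\rho(U_i)\le a_i+2k\bigl(|N_H(S_i)|+b_i\bigr),\qquad\text{so}\qquad\sum_i\bigl(1+\rho(U_i)\bigr)=O(c^2\nu/y).\tag{1}$$

Now process each nonempty $U=U_i$, which has size $2^{O(k)}$. It contains no heavy vertex, so we can afford to scan its adjacency lists. Partition refinement finds the distinct columns of $A[U,V(G')\setminus U]$. By Lemma 7.3 and symmetry, there are at most $3c^2|U|$. Choose a column basis $Z$ among them, so $|Z|=\rho(U)$.

Let $L$ be $G[U\cup Z]$ with the edges inside $Z$ deleted. For subsets of $U$, cut-ranks and row dependencies are the same in $L$ as in $G'$. If $Z=\emptyset$, then $U$ is titanic and becomes one new part.

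Otherwise, consider the cut-rank function of $L$, with the old parts in $U$ and the single vertices of $Z$ as elements. The restriction of $T$ shows that its branchwidth is at most $4k$: deleting the edges inside $Z$ subtracts a submatrix from each cut matrix, so it at most doubles the rank.

Compute a decomposition of width at most $4k$ by Theorem 3. Lemma 7.2, applied with the leaves $Z$, partitions $U$ into at most $3|Z|$ regions, each of order at most $8k$. Partition each region into at most $3^{8k}$ sets that are titanic in $\rho/\mathcal P$. By Lemma 4.5 they are titanic in $\rho$. These are the new parts, and their records are computed from $L$.

The parts outside the sets $U_i$ stay unchanged. There are $O(\nu/y)$ of them, including the parts that meet $R$. In particular, at least two parts remain. By (1), the new bases have total size at most $2^{O(k)}\nu/y$, where the constant in this exponent does not depend on $C$. For large $C$ this is at most $\nu/\sqrt y$.

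Scanning adjacency lists costs $O(\mu(\nu))$, and all other work costs $2^{O(k)}\nu$. ∎

### 7.5 The algorithm for rankwidth

*Proof of Theorem 1.* Sort the vertices by degree once, and apply Lemma 7.1 until $\nu\le y$. Make the remaining parts the children of $V(G)$. The record of this root is computed in time $O(n+m)+2^{O(k)}$.

The values of $\nu$ decrease by a factor of at least $\sqrt y$ per round, so their sum is $O(n)$. A degree $\delta_i$ contributes to $\mu(\nu)$ only when $i\le\nu<2yi$, which happens in at most three rounds. Hence the values $\mu(\nu)$ sum to at most $6m$.

We have built a supported titanic hierarchy in time $2^{O(k)}n+O(m)$. Lemma 6.1 completes the proof. ∎

*Proof of Corollary 2.* If Theorem 1 rejects, the cliquewidth is more than $k$. Otherwise, at the end of Lemma 6.1, continue splitting each torso along its decomposition until all internal degrees are three. Whenever a split creates an edge, store the adjacency matrix between the bases of its two sides.

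Root the tree at an internal edge. For each side $X$ below an edge, label every vertex of $X$ by its row of $A[X,\overline X]$, written in the basis $B_X$. This uses at most $2^k$ labels.

Consider a node with lower sides $X_1,X_2$, and put $X=X_1\cup X_2$. Its model determines, from the labels alone, the edges between $X_1$ and $X_2$ and each vertex's neighbors in $B_{\overline X}$. The matrix on the edge above converts these neighbors into the new label. At the root, the stored matrix determines the remaining edges.

These are the join and relabeling tables in the construction of Oum and Seymour [OS06]. It uses two copies of each nonzero label, hence $2^{k+1}-1$ labels in total, and takes $2^{O(k)}$ time per node. ∎

## 8 Computing graph branchwidth

*Proof of Theorem 4.* By [FK24], in time $2^{O(k)}n$ we obtain a branch decomposition of width at most $2k$ or conclude that the branchwidth is more than $k$. In the first case $|E(G)|=O(kn)$. The borders of all sides can be computed in time $k^{O(1)}n$ by counting incident edges, as in [FK24, Section 7.1].

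A model of a partition of $E(G)$ is the list of the borders of its parts. The border of a union of parts consists of the vertices that occur in the border of a part inside it and of a part outside it. So a hierarchy is supported as soon as each node stores its border.

Root the decomposition at an edge and process it bottom-up, ending with the whole set $E(G)$. For each set $X$ processed, maintain a partition of $X$ into at most $3^{2k}$ titanic sets. The partitions of its two children, together with $\overline X$, give a model with $2^{O(k)}$ parts. In this model, use Lemma 5.1 to partition $X$ into at most $3^{2k}$ titanic sets. They are titanic in the original function by Lemma 4.5. Each one that unites at least two earlier sets becomes a node of the hierarchy.

The set $E(G)$ has order $0$ and becomes the root. This takes $2^{O(k)}n$ time, and Lemma 6.1 completes the proof. ∎
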